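\documentclass[12pt,a4paper,reqno]{article}

\usepackage[a4paper,width=160mm,top=25mm,bottom=30mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\defini}{\textbf}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Seed}{\mathsf{Seed}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Locality of percolation by growing clusters in volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
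\maketitle

\begin{abstract}
Contreras, Martineau and Tassion proved Schramm's Locality Conjecture for
transitive graphs of polynomial growth. We give a short proof of their theorem,
for site and bond percolation, which uses no local uniqueness estimate, no
structure theorem and no coarse-graining. The growth assumption plays no role in
it, so it also recovers the whole conjecture. The argument iterates a
finite-volume version of an exploration due to Diskin, Easo, Radhakrishnan,
Sudakov and Tassion.
\end{abstract}

\section{Introduction}

Schramm's Locality Conjecture, now a theorem, says that the critical probability
of a transitive graph can be read off a large ball, up to a small error, provided
that it is not equal to $1$.

Let us fix the terminology. All our graphs are non-empty, simple, connected and
locally finite. We write $B_r(x)$ for the ball of radius $r$ around $x$, and
finite graphs have $p_c=1$ by convention. A sequence $(\G_k)$ of transitive graphs
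\defini{converges} to a transitive graph $\G_\infty$ if, for every $r$, the rooted
balls of radius $r$ of $\G_k$ and $\G_\infty$ are isomorphic for all large $k$.

The question was put in print by Benjamini, Nachmias and Peres \cite{BNP}, who
treated uniformly non-amenable graphs converging to a tree. Abelian Cayley graphs
were handled in \cite{MT}, in the line of the slab theorem of \cite{GM}, and
graphs of uniform exponential growth in \cite{Hut}. Contreras, Martineau and
Tassion \cite{CMTloc} settled the case where $\G_\infty$ has polynomial growth.
Their proof has two deep inputs: the local uniqueness estimate of \cite{CMTsup}
and the structure theorem of Tessera and Tointon \cite{TT}. Martineau and
Panagiotis \cite{MP} gave another derivation, which also rests on these two
inputs. The general conjecture was proved by Easo and Hutchcroft \cite{EH} for
bond percolation, and their strategy was carried over to site percolation by Tran
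and Nguyen \cite{TN}. Both works use the polynomial growth case as an ingredient.

\paragraph{Locality without structure theory}

The purpose of this note is to give a short proof of the following statement, in
which $p_c$ stands either for $p_c^{\mathsf{site}}$ throughout or for
$p_c^{\mathsf{bond}}$ throughout.

\begin{theorem}\label{thm}
Let $(\G_k)$ be a sequence of transitive graphs converging to a transitive graph
$\G_\infty$. If $p_c(\G_k)<1$ for every $k$, then
\[
p_c(\G_k)\xrightarrow[k\to\infty]{}p_c(\G_\infty).
\]
\end{theorem}

\begin{remark}
The main theorem of \cite{CMTloc} is the case where $\G_\infty$ has polynomial
growth. We drop this assumption because the proof has no use for it.
\end{remark}

The inequality $\liminf p_c(\G_k)\ge p_c(\G_\infty)$ is a classical consequence of
subcritical sharpness, and we recall its proof in Section~\ref{sec:thm}. The
difficulty lies in the inequality $\limsup p_c(\G_k)\le p_c(\G_\infty)$. We prove
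it from scratch: the only percolation results that it requires are the Harris
inequality and the zero--one law.

\paragraph{A finite-size criterion in terms of volume}

Let $p>p_c(\G_\infty)$. In $\G_\infty$, a large ball is very likely to meet an
infinite cluster. In $\G_k$, the same ball is therefore very likely to meet a
cluster of volume at least $n$, where $n$ is as large as we wish when $k$ is
large. We show that this information suffices.

We work with site percolation on graphs that need not be transitive, so that bond
percolation is covered by passing to line graphs. Its law at parameter $p$ is
denoted by $\Pp_p$. For a set $A$ of vertices, let $C(A)$ be the set of endpoints
of the paths $(x_0,\dots,x_\ell)$ such that $\ell\ge0$, $x_0\in A$, and
$x_1,\dots,x_\ell$ are open. In particular, $A\subset C(A)$. Let $\partial A$ be
the set of vertices of $A$ that have a neighbour outside $A$, and let
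$\overline A$ be the set of vertices at distance at most $1$ from $A$.

\begin{definition}
Let $D\ge2$ be an integer. An infinite graph is \defini{$D$-admissible} if its
degrees are smaller than $D$ and every finite set $S$ of vertices satisfies
$|\partial S|\ge\frac1D|S|^{1/5}$. Such a graph satisfies the condition
$\Seed(p,\delta,m,n)$ if each vertex $x$ belongs to a connected set $b(x)$ of at
most $m$ vertices such that
\[
\Pp_p\big(|C(b(x))|<n\big)\le\exp(-5D/\delta^2).
\]
\end{definition}

\begin{proposition}\label{prop}
For all integers $D\ge2$ and $m\ge1$ and every $\delta\in(0,1)$, there is an
integer $n$ with the following property. For every $p\in[0,1]$, every
$D$-admissible graph $\HH$ satisfying $\Seed(p,\delta,m,n)$ has
$p_c^{\mathsf{site}}(\HH)\le p+3\delta$.
\end{proposition}

The idea is that a cluster of volume $n$ has a boundary of size at least of order
$n^{1/5}$. This gives it many opportunities to absorb other clusters of volume
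$n$, and after a small increase of $p$ its volume reaches $n^{7/6}$. This step can
be repeated forever, with summable increases of $p$.

The closest earlier argument is the proof of supercritical sharpness by Diskin,
Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}. We take from it the plan of
the exploration: locate a set lying midway between two targets, look for a fully
open seed there in one layer of sprinkling, and attach the cluster of this seed by
means of a second layer. Seeds and sprinkling go back to \cite{GM}. In
\cite{DERST}, the graph is known to percolate, and the exploration bounds from
below the probability that all attempts succeed. Here, percolation is what we have
to prove. We thus replace connection to infinity by a volume threshold, and we
keep the clusters of the failed attempts as targets for the later ones. The
outcome is a gain of volume with very high probability, in a form that can be
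iterated. An induction with summable sprinkling also drives \cite{EH}, where it
bears on connection probabilities between distant points.

\subsection*{Organisation of the paper}

Section~\ref{sec:prop} establishes Proposition~\ref{prop}, and
Section~\ref{sec:thm} derives Theorem~\ref{thm} from it. This derivation needs to
know that transitive graphs with $p_c<1$ are admissible. That fact follows from
known elementary arguments, which are given in full in Section~\ref{sec:iso}.

\section{Percolation from clusters of large volume}\label{sec:prop}

We first find many places where an exploration is likely to make progress. We then
run the exploration, and finally iterate the resulting estimate.

In Sections~\ref{sec:mid} and~\ref{sec:grow}, we fix a $D$-admissible graph $\HH$
satisfying $\Seed(p,\delta,m,n)$, where $m\ge1$ is an integer, $n\ge1$ is a real
number, $\delta>0$ and $p+2\delta<p_c^{\mathsf{site}}(\HH)$. We use the following
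independent Bernoulli variables:
\begin{itemize}
\item $\omega(v)$ of parameter $p$ and $\zeta(v)$ of parameter $\delta$, for each
vertex $v$,
\item $\xi(u,v)$ of parameter $\delta/D$, for each ordered pair of neighbours
$(u,v)$.
\end{itemize}
Say that $v$ is \defini{$*$-open} if $\omega(v)=1$, or $\zeta(v)=1$, or
$\xi(u,v)=1$ for some $u$. Distinct vertices are $*$-open independently, each with
probability at most $p+2\delta$. We write $C(A)$ for the set defined above in the
configuration $\omega$, and $C^*(A)$ for its analogue in the configuration of
$*$-open vertices. For finite $A$, both are almost surely finite.

\subsection{Midway sets abound}\label{sec:mid}

Let $X^+$ and $X^-$ be deterministic finite sets of vertices, not necessarily
disjoint, and let $X=X^+\cup X^-$. For a finite set $b$, let $Y(b)$ be the set
$C(b\setminus X)$ computed with paths that avoid $X$. Say that $b$ \defini{grabs}
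a set $W\subset X$ if $b$ intersects $W$, or if $\xi(u,v)=1$ for some neighbours
$u\in Y(b)$ and $v\in W$. Consider the events
\[
\I(b)=\{b\text{ grabs }X^+\}
\qquad\text{and}\qquad
\J(b)=\{b\text{ grabs }X^-\}\cup\{|Y(b)|\ge n\}.
\]
They are increasing in $\omega$, in $\xi$ and in $b$. They depend only on the
variables $\omega(u)$ and $\xi(u,\cdot)$ with $u\notin X$. The next lemma is our
version of the mid-ball and sprinkling lemmas of \cite[Section~4]{DERST}.

\begin{lemma}\label{lem:mid}
There is a finite set $S\supset X^+$ such that, for all $x\in S$ and $y\notin S$,
the set $b=b(x)\cup b(y)$ satisfies $\Pp\big(\I(b)\cap\J(b)\big)\ge\frac56$.
\end{lemma}

\begin{proof}
For a vertex $x$, write $\I_x=\I(b(x))$ and $\J_x=\J(b(x))$. We first show that
\begin{equation}\label{eq:neither}
\Pp(\I_x^c\cap\J_x^c)\le e^{-5}<\tfrac1{144}.
\end{equation}
The probability vanishes if $b(x)$ intersects $X$, so assume that it does not. Let
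$Y=Y(b(x))$, and let $K$ be the number of vertices of $X$ adjacent to $Y$. If all
of them are closed in $\omega$, then $C(b(x))=Y$. Since $Y$ is independent of the
restriction of $\omega$ to $X$, we get
\[
\E\big[\one_{|Y|<n}(1-p)^K\big]\le\Pp_p\big(|C(b(x))|<n\big)\le e^{-5/\gamma},
\qquad\text{where }\gamma=\delta^2/D<1.
\]
As $1-p\ge\delta\ge e^{-1/\delta}$, we have
$(1-p)^\gamma\ge e^{-\delta/D}\ge1-\delta/D$. Conditioning on $\omega$ and then
using Jensen's inequality, we obtain
\[
\Pp(\I_x^c\cap\J_x^c)
\le\E\big[\one_{|Y|<n}(1-\delta/D)^K\big]
\le\E\Big[\big(\one_{|Y|<n}(1-p)^K\big)^\gamma\Big]
\le e^{-5},
\]
which is \eqref{eq:neither}. The Harris inequality now gives
$\Pp(\I_x^c)\,\Pp(\J_x^c)<\frac1{144}$. Set
\[
S=X^+\cup\big\{x:\Pp(\J_x^c)>\tfrac1{12}\big\}.
\]
Every $x\in S$ satisfies $\Pp(\I_x^c)\le\frac1{12}$, the event $\I_x$ being sure
when $x\in X^+$. Every $y\notin S$ satisfies $\Pp(\J_y^c)\le\frac1{12}$. The bound
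$\frac56$ follows, because $\I_x\cap\J_y\subset\I(b)\cap\J(b)$.

It remains to see that $S$ is finite. If $x$ is at distance at least $m+n$ from
$X$, then $b(x)$ avoids $X$, and it can grab $X^+$ only if $|Y(b(x))|\ge n$. Hence
$\I_x\subset\J_x$, and \eqref{eq:neither} shows that $x\notin S$.
\end{proof}

\subsection{Large clusters grow under sprinkling}\label{sec:grow}

\begin{lemma}\label{lem:grow}
For every real number $s\ge(D/\delta)^{210m}$ and every finite set $A$ of
vertices,
\[
\Pp_{p+2\delta}\big(|C(A)|<n\,s^{1/6}\big)
\le\Pp_p\big(|C(A)|<s\big)+\exp(-2s^{1/6}).
\]
\end{lemma}

\begin{proof}
Reveal $Y_0=C(A)$ and suppose that $|Y_0|\ge s$. It suffices to prove that,
conditionally on $Y_0$, the event $|C^*(A)|<ns^{1/6}$ has probability at most
$\exp(-2s^{1/6})$.

\medskip
\textbf{We first describe an exploration.} It lasts
$T=\lceil s^{1/5}/D^{2m+1}\rceil$ steps and maintains a family of disjoint finite
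sets, called \defini{pieces}, each of which is either \defini{live} or
\defini{dead}. Initially, the only piece is $Y_0$, and it is live. At any time,
$X^+$ denotes the union of the sets $\overline Y$ over the live pieces $Y$, and
$X^-$ denotes the same union over the dead pieces. The notation of
Section~\ref{sec:mid} refers to the current sets $X^+$ and $X^-$. A step goes as
follows.
\begin{enumerate}
\item Take the set $S$ given by Lemma~\ref{lem:mid}. According to a fixed rule,
choose $x\in\partial S$ at distance more than $2m$ from the vertices $x$ of the
previous steps, and a neighbour $y\notin S$ of $x$. Set $b=b(x)\cup b(y)$.
\item Reveal $\zeta$ on $b$. Unless $\zeta=1$ on the whole of $b$, the step ends
here.
\item Reveal $Y(b)$ and the variables $\xi(u,\cdot)$ for $u\in Y(b)$. The set
$Y(b)$, even if empty, becomes a new piece. If $\I(b)$ fails, this piece is dead.
If $\I(b)$ holds, it is live, and every dead piece $Y$ such that $b$ grabs
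$\overline Y$ becomes live as well.
\end{enumerate}
The choice of $x$ is always possible. Indeed, $S$ is finite and contains $Y_0$, so
that $|\partial S|\ge s^{1/5}/D$, whereas the previous steps rule out at most
$(T-1)D^{2m}<s^{1/5}/D$ vertices. The set $b$ is connected, has at most $2m$
vertices and lies in $B_m(x)$. In particular, the sets $b$ of different steps are
disjoint.

The exploration has two properties.
\begin{itemize}
\item[(a)] At the beginning of a step, the variables $\omega(u)$ and
$\xi(u,\cdot)$ with $u\notin X$ are unrevealed, and so is $\zeta$ on the set $b$
about to be tested. Given the past, they are thus independent and have their
original laws.
\item[(b)] Every live piece is contained in $C^*(A)$, and every dead piece is
contained in a single $*$-open cluster.
\end{itemize}
Property (a) holds because determining a piece $Y$ only requires to look at
$\omega$ on $\overline Y$. Property (b) follows by induction. If Item~3 is
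reached, then $b\cup Y(b)$ is connected and $*$-open, hence lies in a single
$*$-open cluster $Z$. If $b$ grabs $\overline Y$ for some piece $Y$, then $Z$
contains a vertex of $\overline Y$. This implies $Z\subset C^*(A)$ when $Y$ is
live, and $Y\subset Z$ when $Y$ is dead.

\medskip
\textbf{We now keep score.} After $t$ steps, set
\[
\Psi_t=\frac{\text{total size of the live pieces}}{n}
-\text{number of dead pieces}.
\]
We have $\Psi_0\ge0$ and, by (b), $\Psi_T\le|C^*(A)|/n$. A step that ends at
Item~2 leaves the score unchanged. A step that reaches Item~3 decreases it by at
most $1$. If moreover $\I(b)\cap\J(b)$ occurs, the score increases by at least
$1$, since either the new live piece has size at least $n$ or some dead piece
becomes live.

Given the past, Item~3 is reached with probability
$\eta=\delta^{|b|}\ge\delta^{2m}$. Independently of this, $\I(b)\cap\J(b)$ has
probability at least $\frac56$, by (a) and Lemma~\ref{lem:mid}. Therefore,
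\[
\E\big[2^{-(\Psi_{t+1}-\Psi_t)}\,\big|\,\text{past}\big]
\le1-\eta+\eta\big(\tfrac56\cdot\tfrac12+\tfrac16\cdot2\big)
=1-\tfrac\eta4\le\exp\big(-\tfrac14\delta^{2m}\big).
\]
As $s^{1/30}\ge(D/\delta)^{7m}\ge12D\,(D/\delta)^{2m}$, we have
$\frac14\delta^{2m}T\ge3s^{1/6}$. Consequently,
$\E[2^{-\Psi_T}\mid Y_0]\le\exp(-3s^{1/6})$, and Markov's inequality yields
\[
\Pp\big(|C^*(A)|<ns^{1/6}\,\big|\,Y_0\big)
\le\Pp\big(\Psi_T<s^{1/6}\,\big|\,Y_0\big)
\le2^{s^{1/6}}\exp(-3s^{1/6})\le\exp(-2s^{1/6}).\qedhere
\]
\end{proof}

\subsection{The growth can be iterated}

Lemma~\ref{lem:grow} applies to all large sets $A$, with an error that decays
quickly in $|A|$. Its conclusion thus provides the sets $b(x)$ needed to apply it
again, with a smaller $\delta$.

\begin{proof}[Proof of Proposition~\ref{prop}]
Set $s_0=(D/\delta)^{210m}$ and, for $i\ge1$,
\[
\delta_i=i^{-2},\qquad m_i=i^{30},\qquad n_i=\exp\big((7/6)^i\big).
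\]
Fix an integer $j\ge5D$ so large that $\sum_{i\ge j}2\delta_i\le\delta$ and, for
every $i\ge j$,
\begin{equation}\label{eq:scales}
m_i\ge s_0,\qquad n_i\ge(D/\delta_i)^{210m_i},\qquad
\exp(-n_i^{1/6})\le\tfrac1{i(i+1)}.
\end{equation}
This is possible because $\log n_i$ grows exponentially in $i$. We take
$n=\lceil n_j\rceil$, which depends only on $D$, $m$ and $\delta$.

Let $\HH$ be a $D$-admissible graph satisfying $\Seed(p,\delta,m,n)$, and suppose
for contradiction that $p+3\delta<p_c^{\mathsf{site}}(\HH)$. Set $p_j=p+2\delta$
and $p_{i+1}=p_i+2\delta_i$, so that $p_i\le p+3\delta$ for all $i\ge j$. We prove
by induction on $i\ge j$ that every finite set $A$ with $|A|\ge s_0$ satisfies
\begin{equation}\label{eq:ind}
\Pp_{p_i}\big(|C(A)|<n_i\big)\le\big(1-\tfrac1i\big)\exp(-|A|^{1/6}).
\end{equation}
For $i=j$, apply Lemma~\ref{lem:grow} with $s=|A|$. Since $A\subset C(A)$, it
bounds the left-hand side by $\exp(-2|A|^{1/6})\le e^{-1}\exp(-|A|^{1/6})$, which
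is enough.

Assume that \eqref{eq:ind} holds for $i$. Each vertex belongs to a connected set
of exactly $m_i$ vertices. For such a set, the right-hand side of \eqref{eq:ind}
is at most $\exp(-i^5)\le\exp(-5D/\delta_i^2)$. Thus $\HH$ satisfies
$\Seed(p_i,\delta_i,m_i,n_i)$. By \eqref{eq:scales}, we may apply
Lemma~\ref{lem:grow} with these parameters and $s=\max(n_i,|A|)$. We have
$n_is^{1/6}\ge n_{i+1}$, and the event $|C(A)|<s$ is empty unless $s=n_i$. Hence
\begin{align*}
\Pp_{p_{i+1}}\big(|C(A)|<n_{i+1}\big)
&\le\Pp_{p_i}\big(|C(A)|<n_i\big)+\exp(-n_i^{1/6})\exp(-|A|^{1/6})\\
&\le\big(1-\tfrac1i+\tfrac1{i(i+1)}\big)\exp(-|A|^{1/6}),
\end{align*}
which is \eqref{eq:ind} for $i+1$.

Now fix a finite set $A$ with $|A|\ge s_0$. By \eqref{eq:ind} and monotonicity, we
have $\Pp_{p+3\delta}(|C(A)|<n_i)\le e^{-1}$ for all $i\ge j$. So $C(A)$ is
infinite with positive probability at parameter $p+3\delta$. This contradicts
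$p+3\delta<p_c^{\mathsf{site}}(\HH)$.
\end{proof}

\section{Proof of Theorem~\ref{thm}}\label{sec:thm}

The \defini{line graph} $L(\G)$ has the edges of $\G$ as vertices, two of them
being adjacent when they share an endpoint. Bond percolation on $\G$ is site
percolation on $L(\G)$, and
$p_c^{\mathsf{bond}}(\G)=p_c^{\mathsf{site}}(L(\G))$. The following lemma, proved
in Section~\ref{sec:iso}, is the only place where the assumption $p_c(\G_k)<1$
matters.

\begin{lemma}\label{lem:adm}
Let $\G$ be a transitive graph of degree $\Delta$ with $p_c(\G)<1$. Then $\G$ and
$L(\G)$ are $12\Delta^2$-admissible.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm}]
The graph $\G_\infty$ is infinite, since otherwise $\G_k$ would be finite for
large $k$. Let $o$ be one of its vertices, let $\Delta$ be its degree, and set
$D=12\Delta^2$. For large $k$, the graph $\G_k$ has degree $\Delta$, so that
$\G_k$ and $L(\G_k)$ are $D$-admissible.

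\medskip
\textbf{We first prove that $\limsup p_c(\G_k)\le p_c(\G_\infty)$.} We may assume
that $p_c(\G_\infty)<1$. Let $p\in(p_c(\G_\infty),1)$ and $\delta\in(0,1)$. By
Kolmogorov's zero--one law, $p$-percolation on $\G_\infty$ almost surely has an
infinite cluster. We can thus fix $r\ge1$ such that $B_r(o)$ meets an infinite
cluster with probability at least $1-\exp(-5D/\delta^2)$.

For site percolation, let $m=|B_r(o)|$, and let $n$ be given by
Proposition~\ref{prop}. In $\G_\infty$, we have
\[
\Pp_p\big(|C(B_r(o))|<n\big)\le\exp(-5D/\delta^2).
\]
This probability depends only on the rooted ball of radius $r+n$, as one sees by
exploring $C(B_r(o))$ one vertex at a time until $n$ vertices are found. For large
$k$, the graph $\G_k$ therefore satisfies $\Seed(p,\delta,m,n)$ with
$b(x)=B_r(x)$. Proposition~\ref{prop} gives $p_c(\G_k)\le p+3\delta$.

For bond percolation, let $m$ be the number of edges of $B_r(o)$, and let $n$ be
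given by Proposition~\ref{prop}. For an edge $e$, let $b(e)$ be the set of edges
of $B_r(x)$, where $x$ is an endpoint of $e$. This set contains $e$ and is
connected in the line graph, and $C(b(e))$ is infinite as soon as $B_r(x)$ meets
an infinite cluster. As before, $L(\G_k)$ satisfies $\Seed(p,\delta,m,n)$ for
large $k$, whence $p_c(\G_k)\le p+3\delta$.

In both cases, we conclude by letting $\delta$ tend to $0$ and $p$ tend to
$p_c(\G_\infty)$.

\medskip
\textbf{We then recall why $\liminf p_c(\G_k)\ge p_c(\G_\infty)$}; see also
\cite[Section~1.2]{DT} and \cite[Section~14.2]{Pete}. Let $0<p<p_c(\G_\infty)$.
Subcritical sharpness states that, for site or bond percolation on an infinite
transitive graph, the cluster of a vertex has finite expected size when $p<p_c$
\cite{Men,AB,AV}. Let $\varphi_r$ be the expected number of vertices at distance
$r$ from $o$ that are joined to $o$ by an open path in $B_r(o)$, where in the site
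case $o$ itself is not required to be open. Then $\sum_r\varphi_r<\infty$, so we
can fix $r\ge1$ with $\varphi_r<1$. For large $k$, the quantity $\varphi_r$ takes
the same value in $\G_k$. An infinite open self-avoiding path in $\G_k$ splits
into successive portions, each stopped when it first reaches distance $r$ from its
starting point. By the BK inequality \cite[Section~2.3]{Gri}, the probability of
seeing $\ell$ such portions starting from a given vertex is at most
$\varphi_r^\ell$. This tends to $0$, hence $p\le p_c(\G_k)$.
\end{proof}

\section{Isoperimetry of transitive graphs revisited}\label{sec:iso}

It remains to prove Lemma~\ref{lem:adm}. We combine two known arguments, which we
reproduce to show that no structure theory is involved. The first one is the
packing of four balls used by Benjamini, Finucane and Tessera \cite{BFT}. We write
$v(r)$ for the cardinality of a ball of radius $r$.

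\begin{lemma}\label{lem:four}
If $\G$ is transitive and $p_c(\G)<1$, then $v(3r+1)\ge4v(r)$ for every integer
$r\ge0$.
\end{lemma}

\begin{proof}
The graph $\G$ is infinite. By transitivity and a diagonal extraction, it contains
a bi-infinite geodesic $g=(g_i)_{i\in\mathbb Z}$. Suppose that all vertices are
within some distance $R$ of $g$. A vertex at distance $\ell$ from $g_0$ is then
within distance $R$ of some $g_i$ with $\big||i|-\ell\big|\le R$, so the spheres
around $g_0$ have bounded size. These spheres, and likewise the sets of edges
between consecutive spheres, form infinitely many disjoint cutsets of bounded
size. For $p<1$, one of them is almost surely closed, which contradicts
$p_c(\G)<1$.

The distance to $g$ is thus unbounded, and some vertex $z$ lies at distance
exactly $2r+1$ from $g$. Let $g_i$ realise this distance. The balls of radius $r$
around $z$, $g_{i-2r-1}$, $g_i$ and $g_{i+2r+1}$ are disjoint and contained in
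$B_{3r+1}(g_i)$.
\end{proof}

The second one is the inequality of Coulhon and Saloff-Coste \cite{CSC}, extended
to transitive graphs in \cite{SC}. The first case in the proof below is the
non-unimodular one, and corresponds to the non-amenability result of Soardi and
Woess \cite{SW}.

\begin{lemma}\label{lem:csc}
Let $\G$ be a transitive graph of degree $\Delta$, let $S$ be a finite set of
vertices, and let $r\ge1$ be an integer with $v(r)\ge2|S|$. Then
$|\partial S|\ge|S|/\max(\Delta,2r)$.
\end{lemma}

\begin{proof}
Consider an orbit of oriented edges under the automorphism group. Every vertex is
the tail of the same number $a$ of its edges, and the head of the same number
$a'$. The number of edges of the orbit that leave $S$, minus the number of those
that enter $S$, equals $(a-a')|S|$. Both numbers are at most $\Delta|\partial S|$.
So we are done if $a\ne a'$ for some orbit.

Assume now that $a=a'$ for every orbit. For each ordered pair $(x,y)$ at distance
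at most $r$, spread a unit mass uniformly on the geodesics from $x$ to $y$, and
make these paths wait at $y$ until time $r$. For $t<r$, let $F_t(u,w)$ be the
total mass of the paths that are at $u$ at time $t$ and at $w$ at time $t+1$. The
function $F_t$ is invariant under automorphisms, so our assumption gives
$\sum_wF_t(u,w)=\sum_wF_t(w,u)$. In other words, the mass located at $u$ does not
depend on time, hence always equals $v(r)$. The paths that start in $S$ and end
outside $S$ have total mass at least $|S|(v(r)-|S|)\ge\frac12|S|\,v(r)$. Each of
them visits $\partial S$ at one of the times $0,\dots,r-1$. Therefore,
$\frac12|S|\,v(r)\le r\,v(r)\,|\partial S|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:adm}]
The degrees of $\G$ and $L(\G)$ are smaller than $12\Delta^2$. Let $S$ be a finite
non-empty set of vertices of $\G$. Let $\ell$ be the least integer with
$4^\ell\ge2|S|$, and set $r=(3^\ell-1)/2$. Iterating Lemma~\ref{lem:four} from
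$v(0)=1$ gives $v(r)\ge4^\ell\ge2|S|$. Since $3^5\le4^4$, we also have
$2r\le(4^\ell)^{4/5}\le(8|S|)^{4/5}\le6|S|^{4/5}$. Lemma~\ref{lem:csc} thus yields
\[
|\partial S|\ge\frac{|S|^{1/5}}{6\Delta},
\]
and $\G$ is $12\Delta^2$-admissible.

Let now $F$ be a finite set of edges, and let $S$ be the set of their endpoints,
so that $|S|\ge|F|/\Delta$. Each vertex of $\partial S$ is incident to an edge of
$F$ and to an edge outside $F$, hence is an endpoint of an edge belonging to the
boundary $\partial F$ of $F$ in $L(\G)$. It follows that
$|\partial F|\ge\frac12|\partial S|\ge|F|^{1/5}/(12\Delta^2)$.
\end{proof}

\end{document}
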